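\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Definition}{Definition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Remark}{Remark}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Frob}{Frob}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\CC}{\mathcal C}
\newcommand{\NN}{\mathcal N}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\bb}{\mathfrak b}
\newcommand{\cc}{\mathfrak c}
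\newcommand{\ww}{\mathbf w}
\newcommand{\ee}{\mathbf e}
\newcommand{\yy}{\mathbf y}

\begin{document}

\title{Torsion in crystalline deformation rings and modular forms of weight one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p>2$. For an odd irreducible two dimensional mod $p$ representation of $G_\QQ$ which is unramified at $p$, we show that the kernel of the map from the crystalline deformation ring of weight $p$ to the Hecke algebra is isomorphic to the module of mod $p$ Katz cusp forms of weight one. An analogue holds for ordinary rings in every dimension, where the torsion is dual to a deformation ring of irregular weight. We also determine the singularities of all $n$-dimensional crystalline deformation rings of an unramified field $K$ with regular Hodge-Tate weights in $[0,p-1]$. The Hilbert-Samuel multiplicity is $1$, $2$ or $2+2[K:\Qp](n-1)$, and the global rings are torsion free exactly when only multiplicity $1$ occurs.
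\end{abstract}

\section{Introduction}
Fix an odd prime $p$ and a sufficiently large finite extension $E$ of $\Qp$, with ring of integers $\OO$, uniformizer $\pi$ and residue field $k$. The cyclotomic character $\epsilon$ has Hodge-Tate weight $1$, and $M^\vee:=\Hom_\OO(M,E/\OO)$. For a finite extension $K/\Qp$, a representation $\bar\rho\colon G_K\to\GL_n(k)$ and a Hodge type $\ww$, let $R_{\bar\rho}(\ww)$ be Kisin's crystalline ring \cite{Ki1}. This is the reduced $\OO$-flat quotient of the framed deformation ring whose $\bar E$-points are the crystalline lifts of type $\ww$. Its \emph{ordinary part} is defined in the same way from the ordinary crystalline lifts.

Using these rings as local conditions one obtains global deformation rings. Modularity lifting theorems identify the latter with Hecke algebras after inverting $p$, so the obstruction to an integral $R=\TT$ theorem is the $p$-power torsion of the global ring. There is no torsion if the local rings are Cohen-Macaulay, see \cite{KW2}, \cite{Sno}, \cite{HP}. This covers the Fontaine-Laffaille range $[0,p-2]$. One step further the picture changes. Sander \cite{San} showed that for $K=\Qp$, $n=2$, weights $(0,p-1)$ and $\bar\rho$ with scalar semi-simplification, the special fibre has multiplicity $1$, $2$ or $4$, and that the ring is Cohen-Macaulay only in the first case. We compute the torsion which this produces, and extend his result to all dimensions.

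Let $\Sigma$ be a finite set of primes not containing $p$, and let $\bar r\colon G_\QQ\to\GL_2(k)$ be odd, absolutely irreducible and unramified outside $\Sigma$. If $p=5$ we assume, in order to quote \cite{HP}, that the projective image is not $A_5$. Let $R^{ur}$ be the ring of deformations unramified outside $\Sigma$. For a positive multiple $h$ of $p-1$, let $R_h$ be the ring of deformations unramified outside $\Sigma\cup\{p\}$ which factor at $p$ through the ordinary part of the crystalline ring of weights $(0,h)$. For $h=p-1$ this ordinary part is the whole crystalline ring. Put $N=\prod_{\ell\in\Sigma}\ell^{2+\mathrm{sw}_\ell(\bar r)}$, where $\mathrm{sw}$ is the Swan conductor. Let $\mm_{\bar r}$ be the maximal ideal of the Hecke algebra away from $p$ which belongs to $\bar r$ and contains $U_\ell$ for $\ell\in\Sigma$. We write $S_w(A)$ for the Katz cusp forms of weight $w$ and level $\Gamma_1(N)$ over $A$, localized at $\mm_{\bar r}$, and $\TT$ for the Hecke algebra of $S_p(\OO)$, including $T_p$.

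\begin{Theorem}\label{T1}
The $p$-power torsion of $R_h$ is isomorphic to $(R^{ur}/ph)^\vee$ as an $R_h$-module. In particular it is never zero. For $h=p-1$ there is an exact sequence of $R_{p-1}$-modules
\[0\to S_1(\OO/p)\to R_{p-1}\to\TT\to S_1(\OO/p)^\vee\to0.\]
\end{Theorem}

So the weight one forms, including those which do not lift to characteristic zero, are precisely the part of the weight $p$ deformation ring which modular forms of weight $p$ do not see. The local theorem behind this holds in every dimension.

\begin{Theorem}\label{T2}
Let $K/\Qp$ be unramified of degree $f$. Suppose that $\ww$ consists of $n$ distinct weights in $[0,p-1]$ at each embedding, and that $R:=R_{\bar\rho}(\ww)\ne0$. If $\bar\rho$ has no two dimensional unramified direct summand, then $R$ is formally smooth over $\OO$. If it has such a summand $\bar U$, then $R/\pi$ is generically reduced,
\[e(R/\pi)=\left\{\begin{array}{ll}2,&\mbox{if Frobenius is not scalar on }\bar U,\\ 2+2f(n-1),&\mbox{if Frobenius is scalar on }\bar U,\end{array}\right.\]
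and $\dim R-\depth R=f(2n-3)$. The normalization of $R$ is Cohen-Macaulay.
\end{Theorem}

After twisting, this gives the Breuil-M\'ezard multiplicity of every Serre weight in the interior of the lowest alcove, for every $\bar\rho$ having a lift of that weight. For the global consequences let $R^{gl}$ be the deformation ring of an odd polarized $n$-dimensional representation $\bar r$ of a CM field $F$, as in \S\ref{sec:global}. We assume that it is finite over $\OO$, which is known under the usual hypotheses of automorphy lifting.

\begin{Theorem}\label{T3}
\begin{enumerate}
\item Suppose that all local conditions above $p$ are as in Theorem \ref{T2}. Then $R^{gl}$ is $\OO$-torsion free if and only if no $\bar r|_{G_{F_v}}$, $v\mid p$, has a two dimensional unramified direct summand.
\item Suppose that the local conditions above $p$ are formally smooth except at one place, where the local field is $\Qp$ and the condition is ordinary of weights $w_1>\dots>w_n$. Assume that $h=w_j-w_{j+1}$ is divisible by $p-1$ and that no other difference $w_a-w_b$, $a<b$, is $0$ or $\pm1$ modulo $p-1$. Assume that the two dimensional residual subquotient belonging to $w_j,w_{j+1}$ is a twist of an unramified representation. Then
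\[R^{gl}[p^\infty]\cong(R^{irr}/ph)^\vee.\]
Here $R^{irr}$ is the deformation ring of irregular weight in which the lift of this subquotient is required to be $\epsilon^{w_{j+1}}$ times an unramified representation.
\end{enumerate}
\end{Theorem}

The cokernel in Theorem \ref{T1} is well understood. Its relation with weight one goes back to Katz \cite{Kat} and Edixhoven \cite{Edi}, see also \cite{Wie}, \cite{Tay}, \cite{Bao}. That $R^{ur}$ is a weight one Hecke algebra is due to Calegari-Geraghty \cite{CG} and Calegari \cite{Cal}. For $n=2$ and $K=\Qp$ the failure of the Cohen-Macaulay property was known (\cite{San}, and see \cite[\S1.1]{Bao}), and with it the mere existence of torsion follows from commutative algebra. What is new is the identification of the kernel and the results in higher dimension. Kernels of a different origin are studied in \cite{HPW}. We do not treat non-ordinary rings with weights beyond $p-1$, and in part 1 of Theorem \ref{T3} we do not give an arithmetic description of the torsion in general.

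We resolve $R$ by a space of flags, following Kisin, Geraghty \cite{Ger} and Snowden \cite{Sno}. A different resolution for weights in $[0,p]$ is given in \cite{Bar}. Instead of writing down equations as in \cite{San}, we compute the normal bundle of the exceptional curve in \S\ref{sec:norm}. In \S\ref{sec:cond} we identify the quotient of the normalization by $R$ with a \emph{Gorenstein} deformation ring, adapting the doubling argument of \cite{Wie} and \cite{CG}. In the situation of Theorem \ref{T1} the global relations cut this ring by one equation too many, and Koszul duality produces the kernel.

\section{The space of flags}
Let $K/\Qp$ be unramified of degree $f$, with inertia group $I$ and arithmetic Frobenius $\phi$. Let $S$ be the framed deformation ring of $\bar\rho$, with maximal ideal $\mm$. Let $V$ be the universal representation, $\bar V$ its reduction, and $D:=n^2+f\binom n2$.

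For $0\le b-a\le p-2$ let $\CC^{[a,b]}$ be the category of finite subquotients of lattices in crystalline representations with weights in $[a,b]$. It is equivalent to the category of finite Fontaine-Laffaille modules with these weights. We use the following consequences, see \cite{FL} and \cite[\S2.4.1]{CHT}.
\begin{itemize}
\item Weights are additive in exact sequences. Hence an object lies in the subcategory attached to a smaller interval if its Jordan-H\"older factors do.
\item A lattice whose finite quotients lie in $\CC^{[a,b]}$ is crystalline, with the weights of its reduction.
\item Objects which are free over a finite local ring $A'$ lift along surjections $A\to A'$. Extensions between them lift to extensions between given lifts. For a residual object of dimension $m$ with regular weights, the resulting formally smooth framed ring has relative dimension $m^2+f\binom m2$.
\item If $X,Y$ are objects over $k$ and all weights of $Y$ exceed those of $X$, then $\dim\Ext^1(X,Y)=f\dim X\dim Y$.
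\end{itemize}
Let $J_0,J_1\subset\OO[[G_K]]$ be the annihilators of $\CC^{[0,p-2]}$ and $\CC^{[1,p-1]}$. These categories are closed under sums and subquotients. By compactness, a finite module therefore lies in one of them if and only if it is killed by the corresponding ideal.

\begin{Lemma}\label{L1}
Let $\ww$ be as in Theorem \ref{T2} and let $\rho$ be a crystalline lift of type $\ww$. Let $a$ be the dimension of the largest subrepresentation on which $I$ acts by $\epsilon^{p-1}$, and $b$ that of the largest unramified quotient. Then $a,b\le1$ do not depend on $\rho$, and the unramified Jordan-H\"older factors of $\bar V$ have total dimension $a+b$. If $ab=0$, then $R_{\bar\rho}(\ww)$ is formally smooth.
\end{Lemma}
\begin{proof}
By \cite[\S5]{FL}, a simple Fontaine-Laffaille module with weights in $[0,p-1]$ gives an irreducible representation. This representation is unramified exactly when all weights are $0$ or all are $p-1$, and otherwise it determines the module. In a strongly divisible lattice for $\rho$, these two kinds of constituents come from the parts of extreme slope, so they have dimensions $b$ and $a$. Regularity gives $a,b\le1$. The weights of the ramified constituents are determined by $\bar V$, and the remaining weights of $\ww$ determine $a$ and $b$.

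If $ab=0$, then all lifts are nilpotent or all are unipotent in the sense of \cite{FL}. For such objects the Fontaine-Laffaille functor is fully faithful and reaches all lattices, and the deformation ring is formally smooth, see \cite[\S\S2--3]{GL}.
\end{proof}

Until the end of the proof of Proposition \ref{P2} we are in one of two situations.
\begin{itemize}
\item[(A)] $h=p-1$, and $R=R_{\bar\rho}(\ww)$ is non-zero with $a=b=1$.
\item[(B)] $n=2$, $\bar\rho$ is unramified, $h$ is a positive multiple of $p-1$, and $R$ is the ordinary part of the crystalline ring of weights $(0,h)$.
\end{itemize}
In both, $\bar V$ has exactly two unramified Jordan-H\"older factors. The ring $R$ is equidimensional of dimension $D+1$ by \cite{Ki1}, the ordinary part being a union of components \cite{Ger}. Note that $\epsilon^h(I)=1+ph\mathbb Z_p$.

\begin{Definition}
Let $\XX$ be the projective $S$-scheme of $G_K$-stable flags $L\subset W\subset V$ of ranks $1$ and $n-1$ such that $I$ acts on $L$ by $\epsilon^h$ and trivially on $Q:=V/W$, and, if $n>2$, such that $J_0V\subset L$ and $J_1W=0$. We put $M:=W/L$.
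\end{Definition}

\begin{Lemma}\label{L2}
The completed local rings of $\XX$ at closed points are formally smooth over $\OO$. The image of $S$ in $\tilde R:=\Gamma(\XX,\OO_\XX)$ is $R$, and $\XX[1/p]\cong\Spec R[1/p]$.
\end{Lemma}
\begin{proof}
At a closed point, the Jordan-H\"older factors of $M$ are the ramified factors of $\bar V$. They are also those of the middle piece of a crystalline lift. So at any point with values in a finite local ring, $M$ lies in $\CC^{[1,p-2]}$, and its weights are those of $\ww$ other than $0$ and $p-1$.

Let $A\to A'$ be a surjection of finite local rings, and let $(V',L',W')$ be a point over $A'$. Lift $L',M',Q'$ to $L,M,Q$. Lift $W'$ to an extension $W$ of $M$ by $L$ in $\CC^{[1,p-1]}$, and $V'/L'$ to an extension of $Q$ by $M$ in $\CC^{[0,p-2]}$. As $\epsilon$ is ramified modulo $p$, the group $H^2(G_K,-)$ vanishes on modules with unramified Jordan-H\"older factors. Hence the class of the second extension lifts to $H^1(G_K,\Hom(Q,W))$. The reduction of this lift differs from the class of $V'$ by an element of $H^1(G_K,\Hom(Q',L'))$. That element lifts to $A$, again by the vanishing of $H^2$. This proves formal smoothness. In particular $\XX$ is regular and $\OO$-flat.

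At an $\bar E$-point of $\XX$, the representations $W$ and $V/L$ are crystalline. The map $H^1_f(\Hom(Q,W))\to H^1_f(\Hom(Q,M))$ is surjective. Moreover $H^1_f(\Hom(Q,L))=H^1(\Hom(Q,L))$, since $h\ge2$ and so both have dimension $f$, see \cite[\S3]{BK}. Therefore $V$ is crystalline, of the required type. Conversely every $\bar E$-point of $R$ has such a flag. The image of $S$ in $\tilde R$ is thus reduced and flat with the same $\bar E$-points as $R$, so it equals $R$.

Over such a point the flag is unique, also after extension to any $\bar E$-algebra, because $L$ is the $\epsilon^h$-eigenspace of $I$ and $Q=V_I$. So the proper map $\XX[1/p]\to\Spec R[1/p]$ is a closed immersion. It is scheme theoretically dominant, hence an isomorphism.
\end{proof}

\begin{Lemma}\label{L3}
Let $\XX_0:=\XX\times_S\Spec k$. If $\bar V$ has no two dimensional unramified direct summand, then $\XX_0=\Spec k$ and $R$ is formally smooth. Otherwise $\bar V=\bar U\oplus\bar M$ with $\bar U=\bar V^I$, and $\XX_0$ is the scheme of $\phi$-stable lines $L\subset\bar U$, with $W=L\oplus\bar M$.
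\end{Lemma}
\begin{proof}
On $\XX_0$ the line $L$ lies in $\bar V^I$, and $Q$ is a quotient of $\bar V_I$. If $\dim\bar V^I=1$, then $L$ is determined. So is $W$, because $\bar V/\bar V^I$ has only one unramified Jordan-H\"older factor. The case $\dim\bar V_I=1$ is dual. In both cases $\XX_0=\Spec k$, so $\XX\to\Spec S$ is a closed immersion and Lemma \ref{L2} applies.

In the remaining case $\bar U=\bar V^I$ and $\bar V_I$ are two dimensional. The kernel $\bar M$ of $\bar V\to\bar V_I$ then has only ramified factors, so $\bar V=\bar U\oplus\bar M$. Every $W$ contains $\bar M$, which forces $W=L\oplus\bar M$. As $\XX_0$ is non-empty, $\bar M$ lies in $\CC^{[1,p-2]}$. Since $\bar U$ is killed by $J_0$ and $J_1$, every stable line occurs.
\end{proof}

\section{The normalization}\label{sec:norm}
From now on $\bar V=\bar U\oplus\bar M$. Let $u\in\tilde R$ be the eigenvalue of $\phi$ on $Q$.

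The modules $\OO[[G_K/I]]$ and $\bar M$ have no simple subquotient in common. So we can choose $t\in\OO[[G_K]]$ which maps to $\phi$ in the first and kills the second. By Hensel's lemma, the characteristic polynomial of $t$ on $V$ has a factor $P(x)=x^2-sx+s'\in S[x]$ lifting that of $\phi$ on $\bar U$. There is a corresponding idempotent $\ee\in S[t]\subset\End V$, lifting the projection onto $\bar U$. On $\XX$ it acts on $L,M,Q$ by $1,0,1$, since it does so at closed points. Thus
\begin{equation}\label{eq:flag}
L\subset\ee V,\qquad W=L\oplus(1-\ee)V,\qquad t|_Q=u,\qquad t|_L=s-u,\qquad P(u)=0.
\end{equation}

\begin{Proposition}\label{P1}
The ring $\tilde R$ is the normalization of $R$. It is Cohen-Macaulay, $\tilde R/\pi$ is reduced, and $\tilde R=R+Ru$. The multiplicity of $\tilde R/\pi$ with respect to $\mm$ is $2$ if $\phi$ is not scalar on $\bar U$, and $2+2f(n-1)$ if it is.
\end{Proposition}
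\begin{proof}
By Lemma \ref{L2}, $\tilde R$ is normal, finite over $R$, and equal to $R$ after inverting $p$.

If $\phi$ is not scalar, then $\XX_0=\Spec k[u]/(P)$ has length $2$. So $\XX=\Spec\tilde R$, the rings $\tilde R$ and $\tilde R/\pi$ are regular, and $\tilde R=R+Ru$ by Nakayama's lemma. An ideal of colength at most $2$ in a regular local ring is generated by a regular sequence, so the multiplicity is $2$.

Now let $G_K$ act on $\bar U$ through a character $\chi$, so that $\XX_0=\PP^1$. Put $\bar\XX:=\XX\otimes_\OO k$ and let $\NN$ be the normal bundle of $\XX_0$ in $\bar\XX$. As $\XX_0$ is the scheme theoretic fibre, $\NN$ is a subbundle of the trivial bundle with fibre $Z^1:=Z^1(G_K,\End\bar V)$. Its fibre at $L$ is the image of the tangent space of $\bar\XX$, and it contains the coboundaries $B^1$.

After conjugation, a tangent vector has constant flag. Its cocycle then takes values in
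\[\bb\oplus\End\bar M\oplus\Hom(\bar M,L)\oplus\Hom(Q,\bar M),\]
where $\bb\subset\End\bar U$ is the stabilizer of $L$. Let $\nn=\Hom(Q,L)\subset\bb$. The conditions defining $\XX$ say that the first component maps $I$ into $\nn$, and that the other three are Fontaine-Laffaille classes. The space $\Hom(G_K,k)$ has a basis $c_0,\dots,c_f$ with $c_0$ unramified and $c_0(\phi)=1$. The restrictions of $c_1,\dots,c_f$ to $I$ are linearly independent. We obtain
\begin{equation}\label{eq:normal}
\NN/B^1=c_0\bb\oplus\bigoplus_{i=1}^fc_i\nn\oplus(E_0\otimes\OO_{\PP^1})\oplus(E_1\otimes L)\oplus(E_2\otimes Q^{-1}).
\end{equation}
Here $E_0,E_1,E_2$ are the Fontaine-Laffaille classes in $\Ext^1(\bar M,\bar M)$, $\Ext^1(\bar M,\chi)$ and $\Ext^1(\chi,\bar M)$, where $\chi$ has weight $p-1$ in the second group and weight $0$ in the third. So $\dim E_1=\dim E_2=f(n-2)$. The bundles $\bb$ and $\nn$ have degree $-2$, while $L$ and $Q^{-1}$ have degree $-1$. Hence
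\[\deg\NN^*=2+2f+2f(n-2)=2+2f(n-1).\]

The bundle $\NN^*$ is globally generated, so it is a sum of line bundles of degree $\ge0$, and $H^1(\PP^1,\Sym^j\NN^*)=0$ for all $j$. The theorem on formal functions gives $H^1(\bar\XX,\OO_{\bar\XX})=0$. By Nakayama's lemma $H^1(\XX,\OO_\XX)=0$, so $\tilde R/\pi=\Gamma(\bar\XX,\OO_{\bar\XX})$. The same theorem shows that this ring is complete for a filtration with graded ring
\[\Gamma:=\bigoplus_{j\ge0}H^0(\PP^1,\Sym^j\NN^*).\]
This is the homogeneous coordinate ring of a rational normal scroll, or of a cone over one. It is a Cohen-Macaulay domain, generated in degree one, of multiplicity $\deg\NN^*$. Hence $\tilde R/\pi$ is a Cohen-Macaulay domain and $\tilde R$ is Cohen-Macaulay. The image of $\mm$ in $\Gamma_1$ generates $\NN^*$, so it generates an ideal of finite colength in $\Gamma$. Thus $\mm$ generates a reduction of the maximal ideal of $\tilde R/\pi$, and the multiplicity is $\deg\NN^*$.

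Finally consider the restriction map $(Z^1)^*\to\Gamma_1$. Linear functions on the ambient spaces give all sections of the duals of the summands in \eqref{eq:normal}, except for the first summand. There the sequence
\[0\to\OO_{\PP^1}(-2)\to(\End\bar U)^*\otimes\OO_{\PP^1}\to\bb^*\to0\]
gives a one dimensional cokernel. It is spanned by the section $\lambda$ which assigns to an element of $\bb$ its eigenvalue on $Q$, as this is not a linear function of the matrix. The class of $u-\chi(\phi)$ in $\Gamma_1$ restricts to $\chi(\phi)\lambda$ on $c_0\bb$. So $\Gamma$ is generated by this class and the image of $\mm$. It follows that $\tilde R=R[u]$, which is $R+Ru$ by \eqref{eq:flag}.
\end{proof}

\section{The conductor}\label{sec:cond}
Let $C$ be the quotient of $S/ph$ over which $\ee$ commutes with $G_K$, the summand $\ee V$ is unramified, and $(1-\ee)V$ is killed by $J_0$. It classifies the lifts to $\OO/ph$-algebras which are the sum of an unramified lift of $\bar U$ and a lift of $\bar M$ in $\CC^{[1,p-2]}$. Such a lift is given by a decomposition of the underlying module, an arbitrary matrix lifting $\phi|_{\bar U}$, and a lift of $\bar M$. Therefore $C$ is a power series ring over $\OO/ph$, of dimension
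\[4(n-2)+4+(n-2)^2+f\binom{n-2}2=D-c,\qquad c:=f(2n-3).\]

\begin{Proposition}\label{P2}
The ring $C$ is a quotient of $R$, and there is an exact sequence of $R$-modules
\[0\to R\to\tilde R\to C\to0.\]
\end{Proposition}
\begin{proof}
Let $\cc:=\{r\in S: ru\in R\}$. By Proposition \ref{P1} we have $\tilde R/R\cong S/\cc$, so we must show that $\cc=\ker(S\to C)$.

Let $Z$ be the $C$-scheme of $\phi$-stable lines $L\subset\ee V$. Setting $W=L\oplus(1-\ee)V$ defines a map $Z\to\XX$. The matrix of $\phi$ on $\ee V$ is universal, so the discriminant $\delta$ of $P$ is a non-zero divisor in $C$. After inverting it, $Z=\Spec C[1/\delta][u]/(P)$. Hence $1$ and $u$ are linearly independent over $C$ on $Z$. A relation $ru=r'$ with $r,r'\in S$ therefore forces $r$ to vanish in $C$.

For the other inclusion let $g\in I$. By \eqref{eq:flag}, the image of $(t-u)\ee$ lies in $L$, and $(t-s+u)\ee$ kills $W$, which contains $(g-1)V$. So we have identities of matrices over $\tilde R$:
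\[(g-\epsilon^h(g))(t-u)\ee=0,\qquad(t-s+u)\ee(g-1)=0.\]
They show that the entries of $(g-\epsilon^h(g))\ee$ and of $\ee(g-1)$ lie in $\cc$. Multiplying by $\ee$ and subtracting, we find $\epsilon^h(g)-1\in\cc$, and so $ph\in\cc$.

We now work over $S/\cc$, where $(g-1)\ee=\ee(g-1)=0$ for all $g\in I$. Thus $I$ acts trivially on $\ee V$ and preserves $(1-\ee)V$. As $\bar M^I=\bar M_I=0$, we get $\ee V=V^I$ and $(1-\ee)V=\sum_{g\in I}(g-1)V$. Both are stable under $G_K$. Finally, if $n>2$, then $J_0V\subset L\subset\ee V$ on $\XX$, so $(1-\ee)J_0=0$ already over $R$. Hence $S\to S/\cc$ factors through $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The first assertion follows from Lemmas \ref{L1} and \ref{L3}. If $\bar U$ exists, we are in situation (A). By Proposition \ref{P2}, the kernel and cokernel of $R/\pi\to\tilde R/\pi$ have dimension $D-c<D$. So Proposition \ref{P1} gives the multiplicity and generic reducedness. The $R$-modules $\tilde R$ and $C$ are Cohen-Macaulay of dimensions $D+1$ and $D-c$. Hence $\depth R=D-c+1$.
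\end{proof}

We record the same structure for the ordinary rings in part 2 of Theorem \ref{T3}.

\begin{Corollary}\label{C1}
Let $K=\Qp$, and let $R'$ be the ordinary part of the crystalline ring of weights $w_1>\dots>w_n$, assumed non-zero, under the hypotheses of Theorem \ref{T3}, part 2. Then $R'$ is a power series ring over the ring $R$ of situation (B) for the two dimensional subquotient, twisted by $\epsilon^{-w_{j+1}}$. The ring $R'\otimes_RC$ is the local ring of irregular weight modulo $ph$.
\end{Corollary}
\begin{proof}
The representation $\bar V$ has a unique filtration whose graded pieces belong, in order, to $w_1,\dots,w_{j-1},\{w_j,w_{j+1}\},w_{j+2},\dots,w_n$. Let $\mathfrak p\subset\End\bar V$ be its stabilizer, with nilradical $\mathfrak u$. The congruence conditions give $H^0(G_K,\End\bar V/\mathfrak p)=0$ and $H^2(G_K,\mathfrak u)=0$. By the first, the lifts to which the filtration extends form a closed subfunctor. By the second, this subfunctor is formally smooth over the lifts of the graded pieces.

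Require the two dimensional piece to factor through $R$ after twisting, and the other pieces to be unramified twists of $\epsilon^{w_i}$. We obtain a power series ring over $R$, which is reduced and flat. Its $\bar E$-points are the ordinary lifts of the given weights. They are crystalline because no two weights differ by $1$. So this ring is $R'$. The last assertion follows from the definition of $C$.
\end{proof}

\section{Global deformation rings}\label{sec:global}
We isolate the commutative algebra. Let $(R_v)$ be a finite family of complete local $\OO$-flat algebras with residue field $k$. Each is either formally smooth, in which case $\tilde R_v:=R_v$, or \emph{singular}. By singular we mean a power series ring over one of the rings $R$ of Proposition \ref{P2}. It then comes with an exact sequence
\[0\to R_v\to\tilde R_v\to C_v\to0\]
in which $C_v$ is Gorenstein of dimension $\dim R_v-1-c_v$, with $c_v\ge1$. In particular a singular $R_v$ is not Cohen-Macaulay.

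Let $B$ be a complete local $\OO$-flat complete intersection with residue field $k$. Let $A$ be the completed tensor product of $B$ and the $R_v$, and let $\tilde A$ be that of $B$ and the $\tilde R_v$.

\begin{Proposition}\label{P3}
Let $\yy=(y_1,\dots,y_q)$ be a sequence in the maximal ideal of $A$, with $q\le\dim A-1$, such that $R^{gl}:=A/(\yy)$ is finite over $\OO$. Put $\tilde R^{gl}:=\tilde A/(\yy)$.
\begin{enumerate}
\item The ring $\tilde R^{gl}$ is $\OO$-flat, and the kernel of $R^{gl}\to\tilde R^{gl}$ is $R^{gl}[p^\infty]$.
\item The ring $R^{gl}$ is $\OO$-flat if and only if no $R_v$ is singular.
\item If exactly one $R_v$ is singular and $c_v=1$, then with $C^{gl}:=R^{gl}\otimes_{R_v}C_v$ there is an exact sequence of $R^{gl}$-modules
\[0\to(C^{gl})^\vee\to R^{gl}\to\tilde R^{gl}\to C^{gl}\to0.\]
\end{enumerate}
\end{Proposition}
\begin{proof}
Finiteness shows that $q=\dim A-1$ and that $(\pi,\yy)$ is a system of parameters. The $A$-module $\tilde A$ is maximal Cohen-Macaulay, so $(\yy,\pi)$ is a regular sequence on it. As $A[1/p]=\tilde A[1/p]$, this proves 1, and also the ``if'' part of 2.

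Suppose that $R^{gl}$ is flat. It has the same rank as $\tilde R^{gl}$, and $\tilde A/A$ has smaller dimension than $A$. Therefore
\[\mathrm{length}\,A/(\pi,\yy)=\mathrm{length}\,\tilde A/(\pi,\yy)=e((\pi,\yy),\tilde A)=e((\pi,\yy),A).\]
By \cite[Theorem 17.11]{Mat} the ring $A$ is Cohen-Macaulay. It is faithfully flat over each $R_v$, so no $R_v$ is singular.

In case 3 we have an exact sequence $0\to A\to\tilde A\to C_A\to0$, where $C_A:=A\otimes_{R_v}C_v$ is Gorenstein of dimension $q-1$. The Koszul homology $H_1(\yy;\tilde A)$ vanishes, so the long exact sequence reads
\[0\to H_1(\yy;C_A)\to R^{gl}\to\tilde R^{gl}\to C^{gl}\to0.\]
The ring $C_A/(\yy)=C^{gl}$ is Artinian. Hence the ideal $(\yy)$ of $C_A$ contains a regular sequence $\mathbf z$ of length $q-1$. By \cite[Theorem 1.6.16]{BH},
\[H_1(\yy;C_A)\cong\Hom_{C_A}(C^{gl},C_A/(\mathbf z)).\]
The ring $C_A/(\mathbf z)$ is Artinian and Gorenstein, so the right hand side is the Matlis dual $(C^{gl})^\vee$.
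\end{proof}

Now let $F$ be an imaginary CM field, and let $\bar r$ be a totally odd polarized $n$-dimensional representation as in \cite{CHT}, \cite{BLGGT}. Assume that $\zeta_p\notin F$ and that $\bar r$ is absolutely irreducible on $G_{F(\zeta_p)}$. Fix a lift of the multiplier. Fix a finite set of places of $F^+$, all split in $F$, containing the places above $p$ and those where $\bar r$ or the multiplier ramifies, and choose a place of $F$ above each. At $v\mid p$ we impose a non-zero union of components $R_v$ of a crystalline ring of regular weight, and at the other chosen places we impose no condition. Let $R^{gl}$ be the resulting deformation ring.

The local rings away from $p$ are flat complete intersections of relative dimension $n^2$ by \cite[Theorem 2.5]{Sho}. Thus \cite[Corollary 2.2.12]{CHT} and the Euler characteristic count in \cite[Proposition 1.5.1]{BLGGT} give a presentation $R^{gl}=A/(y_1,\dots,y_q)$ with $q\le\dim A-1$. Here we count the framing variables among the relations. For the finiteness of $R^{gl}$ under automorphy and adequacy hypotheses, see \cite[\S10]{Tho} and \cite[\S4]{BLGGT}, together with \cite{GL}.

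\begin{proof}[Proof of Theorem \ref{T3}]
Part 1 follows from Theorem \ref{T2} and Proposition \ref{P3}.2. In part 2, Corollary \ref{C1} shows that there is exactly one singular place, with $c_v=1$ and $C^{gl}=R^{irr}/ph$. So Proposition \ref{P3}.1 and \ref{P3}.3 apply.
\end{proof}

\section{Weight one}
We return to the notation of Theorem \ref{T1}. Let $R$ be the local ring of situation (B) for $\bar r|_{G_{\Qp}}$, so that $c=1$. The representation $\bar r$ is modular by \cite{KW1}. Being unramified at $p$, it stays absolutely irreducible over $\QQ(\zeta_p)$.

\begin{Lemma}\label{L4}
The ring $R_h$ is finite over $\OO$ and has a presentation as in Proposition \ref{P3}, with $A$ a power series ring over $R$. The ring $R_{p-1}[1/p]$ is reduced.
\end{Lemma}
\begin{proof}
Let $\psi$ be $\epsilon^h$ times the Teichm\"uller lift of $\det\bar r$, and write $R^\psi$, $R_h^\psi$ for the quotients with determinant $\psi$. Let $\Delta$ be the Galois group of the maximal abelian $p$-extension of $\QQ$ unramified outside $\Sigma$, which is finite. As $p$ is odd, twisting gives compatible isomorphisms $R\cong R^\psi[[z]]$ and $R_h\cong R_h^\psi\otimes\OO[\Delta]$.

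By \cite[Theorem 1.5]{HP}, the global crystalline ring of weights $(0,h)$ and determinant $\psi$ is finite over $\OO$, with reduced generic fibre. The ring $R_h^\psi$ is a quotient of it, and is equal to it for $h=p-1$ by Lemma \ref{L1}. This proves finiteness and reducedness.

By \cite[\S4.1]{Ki2} we can write
\[R_h^\psi=R^\psi[[x_1,\dots,x_g]]/(y_1,\dots,y_{g+4}),\]
where three of the relations remove the framing. The ring $R^\psi$ has relative dimension $4$. Finally $\OO[\Delta]$ is a complete intersection, so it is the quotient of some $\OO[[z,z_1,\dots,z_m]]$ by $m+1$ elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The ring $C$ classifies unramified lifts modulo $ph$, so $C^{gl}=R^{ur}/ph$. Lemma \ref{L4} and Proposition \ref{P3} give an exact sequence
\begin{equation}\label{eq:main}
0\to(R^{ur}/ph)^\vee\to R_h\to\tilde R_h\to R^{ur}/ph\to0
\end{equation}
with $\tilde R_h$ flat. This proves the first assertion.

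Let $h=p-1$. Let $\TT'\subset\TT$ be generated by the diamond operators and the $T_m$ with $p\nmid m$. By \cite[Theorem 4.1]{KW1}, every $\bar E$-point $r$ of $R_{p-1}$ comes from a newform of weight $p$ and level prime to $p$. For $\ell\in\Sigma$ the exponent of $\ell$ in its level is $2+\mathrm{sw}_\ell(\bar r)-\dim r^{I_\ell}$. On the space of oldforms which it spans at level $N$, the characteristic polynomial of $U_\ell$ at the prime $\ell$ is therefore $x$ times a polynomial whose roots are $p$-adic units. So each such newform contributes exactly one line to $S_p(\OO)\otimes\bar E$, and $U_\ell=0$ on it.

It follows that $\TT'$ is reduced and that $R_{p-1}\to\TT'$ is surjective. By Lemma \ref{L4} this map is an isomorphism after inverting $p$. We may thus regard $\tilde R_{p-1}=\TT'+\TT'u$ as a subring of $\TT'[1/p]$. There $T_p=u+p^{p-1}\langle p\rangle u^{-1}$. Since $u^{-1}=(s-u)/s'$, the operator $T_p$ is a unit of $\TT'$ times $u$, plus an element of $\TT'$. Hence $\tilde R_{p-1}=\TT$, and \eqref{eq:main} gives $\TT/\TT'\cong R^{ur}/p$.

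It remains to identify the dual of $\TT/\TT'$. We have $N\ge5$, because by Minkowski's bound no number field other than $\QQ$ is tamely ramified at $2$ and unramified at all other primes. So $S_p(\OO/p)=S_p(\OO)/p$, and the pairing $(T,g)\mapsto a_1(Tg)$ identifies this module with $\Hom_\OO(\TT,\OO/p)$. A form which kills $\TT'$ has $a_m=0$ for all $m$ prime to $p$, that is, it lies in the kernel of $\theta=q\,\frac{d}{dq}$. The converse holds since this kernel is stable under $\TT'$.

By \cite{Kat}, see also \cite[\S4]{Edi}, the map $g(q)\mapsto g(q^p)$ is an isomorphism from weight one cusp forms modulo $p$ onto the kernel of $\theta$ in weight $p$. It commutes with the Hecke operators away from $p$. As $\TT/\TT'$ is killed by $p$, we obtain
\[(R^{ur}/p)^\vee\cong\Hom_\OO(\TT/\TT',\OO/p)\cong S_1(\OO/p).\]
Substituting this into \eqref{eq:main} finishes the proof.
\end{proof}

\begin{Remark}
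If $\bar r$ has a lift to characteristic zero which is unramified outside $\Sigma$, then the torsion of $R_h$ has exponent exactly $p^{1+v_p(h)}$, which is unbounded in $h$. For example, let $\bar r$ be the two dimensional representation of the Galois group $S_3$ of the Hilbert class field $H$ of $\QQ(\sqrt{-23})$. Let $\Sigma=\{23\}$ and $p\ne3,11,23$. The field $H$ has class number one and its primes above $23$ have degree one, so it has no non-trivial $p$-extension unramified outside $23$. Hence $R^{ur}=\OO$ and $R_h[p^\infty]\cong\OO/ph$.
\end{Remark}

\end{document}
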